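\documentclass[12pt]{amsart}
\usepackage{times}
\usepackage{amsfonts}
\usepackage{amsthm}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{zs}{Zero-in-the-Spectrum Theorem for $2$-Complexes}

\begin{document}

\title{Zero is in the spectrum of every finite $2$-complex}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} If $X$ is a finite connected $2$-complex, then one of the
Laplacians on the $\ell^2$-cochains of its universal cover is not
invertible. This settles the zero-in-the-spectrum question for finite
complexes in the one dimension left open by the counterexamples of Farber
and Weinberger. The same conclusion holds for every closed $4$-manifold
which is not aspherical.
\end{abstract}
\maketitle

In [10] Lott surveys the zero-in-the-spectrum question. Given a closed
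Riemannian manifold or a finite complex, consider the Laplacians
$\Delta_0, \Delta_1, \ldots$ on the square summable forms or cochains of its
universal cover. The question is whether zero must lie in the spectrum of at
least one of them. It goes back to Gromov [6], who was concerned with
aspherical manifolds. The answer is yes for graphs, for surfaces, and, given
geometrization, for $3$-manifolds ([10], [11]). In general it is no. Farber
and Weinberger [5] found a finite $3$-complex, and closed manifolds of every
dimension $n \geq 6,$ for which all the Laplacians are invertible. Their
fundamental group is $\mathbb F_2 \times \mathbb F_2 \times \mathbb F_2,$ and
Higson, Roe and Schick [7] extended the construction to other groups. An
account is given in [12, Chapter 12].

Two low dimensional cases discussed in [10] are out of reach of these
constructions: finite $2$-complexes and closed $4$-manifolds. In both of them
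the $\ell^2$-Euler characteristic formula provides a harmonic cochain unless
$\chi = 0,$ and the problem comes down to the implication
\[ \Delta_1 \text{ is invertible} \ \Longrightarrow \ \chi > 0. \]
For $2$-complexes the missing case is that of the groups of deficiency one.
There $\ell^2$-Betti numbers can all vanish, and one has to decide whether a
square system made of Fox derivatives can have a bounded inverse.

We prove the implication for all finite $2$-complexes, and for all closed
$4$-manifolds which are not aspherical. No assumption is made on the
fundamental group. Both results follow from one fact about an infinite
universal cover $Y$ of a finite complex of any dimension: if $\Delta_1$ is
invertible, then orthogonal projection is an embedding
\[ H^2_c(Y;\mathbb Z) \hookrightarrow \ker \Delta_2. \]
Aspherical $4$-manifolds are not settled here. For them the answer is known
to be positive under a mild condition on the group [14].

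The proof is short. A cochain with integral coboundary can be exponentiated
to a circle valued function on the vertices. The linear hypothesis on
$\Delta_1$ is then applied to this function, regarded as complex valued.
Passing between circle valued maps and their phases is a standard device in
the study of Sobolev maps into the circle (see [4]), and reducing the inverse
of an integral convolution operator modulo $1$ is how Lind and Schmidt [9]
produce homoclinic points. I have not seen either idea applied to the present
question.

There are four sections. Notation and standard facts are collected in the
first. The second shows how to round an $\ell^p$-cochain to a finitely
supported integral one, and the third deduces the theorem. The fourth
contains applications to deficiency, $4$-manifolds, Kazhdan groups,
Novikov-Shubin invariants, and Birman's inverse function theorem.

\section{Preliminaries}

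Unless otherwise stated, $X$ is a finite connected CW complex, $\Gamma$ is
its fundamental group, and $Y$ is its universal cover. Cochains are cellular,
and $\delta_j$ or $\delta$ is the coboundary on $j$-cochains. Thus
$\delta u(e) = u(e_+) - u(e_-)$ for a function $u$ on the vertices and an
oriented edge $e$ from $e_-$ to $e_+.$ The cohomology of the finitely
supported integral cochains is $H^j_c(Y;\mathbb Z).$ For $1 \leq p < \infty$
write $\ell^pC^j(Y)$ for the $p$-summable complex cochains. The coboundary is
bounded on these spaces, and we set
\[ \ell^pH^j(Y) = \ker \big( \delta_j|_{\ell^pC^j(Y)} \big) \, / \,
\delta_{j-1}\big( \ell^pC^{j-1}(Y) \big). \]
No closure is taken in the denominator. The Laplacian on $\ell^2C^j(Y)$ is
$\Delta_j = \delta_j^*\delta_j + \delta_{j-1}\delta_{j-1}^*,$ and
$\beta_j(Y)$ is the von Neumann dimension of its kernel.

We use the following standard facts ([12, Chapters 1, 2 and 12]).

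\begin{itemize}
\item $\beta_j(Y) = 0$ if and only if $\ker \Delta_j = 0,$ and
$\chi(X) = \sum_j (-1)^j \beta_j(Y).$ If $\Gamma$ is infinite, then
$\beta_0(Y) = 0.$ If $X$ is a closed $n$-manifold, then
$\beta_j(Y) = \beta_{n-j}(Y).$
\item For infinite $\Gamma,$ $\ell^2H^1(Y) = 0$ if and only if $\Gamma$ is
nonamenable and $\beta_1(Y) = 0.$
\item If $X$ is a triangulated closed Riemannian manifold, then $\Delta_j$ is
invertible if and only if zero is not in the spectrum of the Hodge Laplacian
on the $L^2$ $j$-forms of $Y.$
\end{itemize}

Only two of the corollaries need the next lemma, which is well known.

\begin{lemma} If $\Delta_1$ is not invertible, then
$H^1(\Gamma;\mathcal H) \neq 0$ for some unitary representation $\mathcal H$
which is weakly contained in the regular representation.
\end{lemma}

\begin{proof} Choose unit vectors $x_k \in \ell^2C^1(Y)$ with
$\langle \Delta_1 x_k, x_k \rangle \rightarrow 0.$ Let $\mathcal H$ be an
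ultrapower of $\ell^2(\Gamma).$ It is weakly contained in $\ell^2(\Gamma).$
Since $X$ has finitely many edges, $(x_k)$ defines a unit vector $x$ among
the $1$-cochains of $X$ with coefficients in $\mathcal H,$ and
$\delta_1 x = 0 = \delta_0^* x.$ So $x$ is a nonzero cocycle orthogonal to
the coboundaries. Finally $H^1(X;\mathcal H) = H^1(\Gamma;\mathcal H).$
\end{proof}

\section{Rounding Cochains}

The first lemma involves no group action.

\begin{lemma} Let $Y$ be a simply connected CW complex with infinitely many
vertices whose $1$-skeleton has bounded degree, and let $1 \leq p < \infty.$
Assume that every complex function $u$ on the vertices with
$\delta u \in \ell^p$ is the sum of a constant and an $\ell^p$ function.
Suppose $h$ is a real $\ell^p$ $1$-cochain such that $\delta h$ takes integer
values. Then
\[ h = m + \delta \phi, \]
where $m$ is a finitely supported integral $1$-cochain and $\phi$ is a real
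$\ell^p$ function.
\end{lemma}

\begin{proof} Because $\delta h$ is integral, $\exp(2\pi i h)$ is a
$1$-cocycle with values in the circle group $\mathbb T.$ Because $Y$ is
simply connected, it is a coboundary. That is, there is a function $u$ from
the vertices to $\mathbb T$ such that for every edge $e$
\[ u(e_+) = u(e_-) \exp(2 \pi i h(e)). \]
Now regard $u$ as a complex valued function. We have
\[ |\delta u(e)| = |\exp(2\pi i h(e)) - 1| \leq 2\pi |h(e)|, \]
so $\delta u \in \ell^p.$ By assumption $u - c \in \ell^p$ for some
$c \in \mathbb C.$ There are infinitely many vertices, so $u$ takes values
arbitrarily close to $c,$ whence $|c| = 1.$ After dividing $u$ by $c$ we may
assume that $u - 1 \in \ell^p.$

Write $u = \exp(2\pi i \phi)$ with $-\frac12 < \phi \leq \frac12.$ Then
$4|\phi| \leq 2|\sin \pi \phi| = |u - 1|,$ so $\phi \in \ell^p.$ The degrees
being bounded, $m = h - \delta\phi$ is in $\ell^p$ too. For every edge $e,$
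\[ \exp(2\pi i m(e)) = \exp(2\pi i h(e)) \, u(e_-) \, u(e_+)^{-1} = 1. \]
Thus $m$ takes integer values, and an integer valued $\ell^p$ cochain has
finite support.
\end{proof}

We return to the universal cover $Y$ of a finite connected complex $X.$

\begin{lemma} Suppose $\Gamma$ is infinite and $\ell^pH^1(Y) = 0$ for some
$1 \leq p < \infty.$ Then $H^0_c(Y;\mathbb Z) = H^1_c(Y;\mathbb Z) = 0,$ and
the natural map
\[ H^2_c(Y;\mathbb Z) \longrightarrow \ell^pH^2(Y) \]
is injective.
\end{lemma}

\begin{proof} $H^0_c(Y;\mathbb Z)$ vanishes since $Y$ is connected and
infinite. If $m$ is a finitely supported integral $1$-cocycle, then
$m = \delta v$ for some $v \in \ell^p.$ By connectedness $v$ is constant
modulo $\mathbb Z.$ It takes arbitrarily small values, so it is integer
valued, and therefore finitely supported. Hence $H^1_c(Y;\mathbb Z) = 0.$

If $u$ is a function with $\delta u \in \ell^p,$ then $\delta u$ is an
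$\ell^p$ cocycle. So $\delta u = \delta v$ with $v \in \ell^p,$ and $u - v$
is constant. This verifies the assumption of Lemma 2.1. Now let $n$ be a
finitely supported integral $2$-cocycle and suppose $n = \delta h$ with
$h \in \ell^pC^1(Y).$ Replacing $h$ by its real part, we may take it to be
real. Lemma 2.1 gives $h = m + \delta\phi,$ and so $n = \delta m$ with $m$
integral and finitely supported.
\end{proof}

The last ingredient is a standard piece of homological algebra.

\begin{lemma} $H^j_c(Y;\mathbb Z) \neq 0$ for some $j \leq \dim X.$
\end{lemma}

\begin{proof} The cellular chain complex $C_*(Y)$ is a bounded complex of
finitely generated free $\mathbb Z\Gamma$-modules. The complex of finitely
supported integral cochains is its dual,
$\operatorname{Hom}_{\mathbb Z\Gamma}(C_*(Y), \mathbb Z\Gamma).$ If this dual
were exact, then it would be chain contractible, being a bounded complex of
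free modules. Dualizing a contraction would give a contraction of $C_*(Y).$
This is impossible, as $H_0(Y;\mathbb Z) = \mathbb Z.$
\end{proof}

\section{The Theorem}

\begin{theorem} Let $X$ be a finite connected complex of any dimension with
infinite fundamental group. If $\Delta_1$ is invertible, then
$H^0_c(Y;\mathbb Z) = H^1_c(Y;\mathbb Z) = 0,$ and the orthogonal projection
onto $\ker \Delta_2$ induces an injective homomorphism
\[ H^2_c(Y;\mathbb Z) \longrightarrow \ker \Delta_2. \]
In particular, if $H^2_c(Y;\mathbb Z) \neq 0,$ then $\beta_2(Y) > 0.$
\end{theorem}

\begin{proof} Let $Z$ be the kernel of $\delta_1$ in $\ell^2C^1(Y).$ Since
$\delta_1\delta_0 = 0,$ the operator $\Delta_1$ is the direct sum of
$\delta_0\delta_0^*$ acting on $Z$ and $\delta_1^*\delta_1$ acting on
$Z^{\perp}.$ Both summands are invertible. The invertibility of the first
shows that $Z = \delta_0(\ell^2C^0(Y)),$ i.e., $\ell^2H^1(Y) = 0.$ The
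invertibility of the second shows that $\delta_1$ is bounded below on
$Z^{\perp},$ and so has closed range. Consequently
\[ \ker \delta_2 = \delta_1(\ell^2C^1(Y)) \oplus \ker \Delta_2, \]
and the projection onto $\ker \Delta_2$ identifies $\ell^2H^2(Y)$ with
$\ker \Delta_2.$ Now apply Lemma 2.2 with $p = 2.$
\end{proof}

\begin{zs} Let $X$ be a finite connected complex of dimension at most $2.$
If $\chi(X) \leq 0,$ then zero is in the spectrum of $\Delta_1.$ If
$\chi(X) > 0,$ then zero is an eigenvalue of $\Delta_0$ or of $\Delta_2.$
\end{zs}

\begin{proof} The second statement follows from
$\chi(X) = \beta_0(Y) - \beta_1(Y) + \beta_2(Y).$ For the first, assume that
$\Delta_1$ is invertible. Then $\beta_1(Y) = 0,$ so
\[ \chi(X) = \beta_0(Y) + \beta_2(Y), \]
and we must show that this is positive. If $\Gamma$ is finite, then
$\beta_0(Y) = 1/\#\Gamma > 0.$ If $\Gamma$ is infinite, then
$H^0_c(Y;\mathbb Z)$ and $H^1_c(Y;\mathbb Z)$ vanish by Theorem 3.1. Lemma
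2.3 forces $H^2_c(Y;\mathbb Z) \neq 0,$ and Theorem 3.1 gives
$\beta_2(Y) > 0.$
\end{proof}

\begin{remark} The assumption in degree one cannot be dropped from Lemma 2.2.
If $X$ is a closed orientable surface of genus at least two, then
$H^2_c(Y;\mathbb Z) = \mathbb Z,$ while $\ell^2H^2(Y) = 0$ by duality and
nonamenability. Nor does Theorem 3.1 have an analogue one degree higher. For
the $3$-complex of [5] all the Laplacians are invertible, and yet
$H^3_c(Y;\mathbb Z) \neq 0$ by Theorem 3.1 and Lemma 2.3. Thus $3$ is exactly
the least dimension of a finite complex without zero in its spectrum.
\end{remark}

\section{Five Corollaries}

A group of positive deficiency maps onto $\mathbb Z,$ so it has nonzero first
cohomology with trivial coefficients. The first corollary finds such
cohomology with tempered coefficients as well.

\begin{corollary} If $\Gamma$ has a finite presentation with more generators
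than relators, then $H^1(\Gamma;\mathcal H) \neq 0$ for some unitary
representation $\mathcal H$ weakly contained in the regular representation.
\end{corollary}

\begin{proof} The presentation complex has $\chi \leq 0.$ Apply the theorem
and Lemma 1.1.
\end{proof}

\begin{corollary} Let $M$ be a closed connected Riemannian $4$-manifold which
is not aspherical. If $\Delta_1$ is invertible, then $\chi(M) > 0.$ In all
cases zero is in the spectrum of $\Delta_0,$ $\Delta_1$ or $\Delta_2.$
Consequently the zero-in-the-spectrum question has a positive answer for
every closed $4$-manifold whose fundamental group embeds coarsely in Hilbert
space.
\end{corollary}

\begin{proof} Triangulate $M$ and assume that $\Delta_1$ is invertible. Then
$\beta_1(Y) = \beta_3(Y) = 0,$ so $\chi(M) = 2\beta_0(Y) + \beta_2(Y).$ If
$\Gamma$ is finite, then $\beta_0(Y) > 0$ and we are done. Suppose $\Gamma$
is infinite. The manifold $Y$ is simply connected, hence orientable, and
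Poincar\'e duality gives
\[ H_j(Y;\mathbb Z) \cong H^{4-j}_c(Y;\mathbb Z). \]
By Theorem 3.1 this vanishes for $j = 3, 4,$ and of course
$H_1(Y;\mathbb Z) = 0.$ Since $Y$ is not contractible, the theorems of
Hurewicz and Whitehead show that $H_2(Y;\mathbb Z) \neq 0.$ Hence
$H^2_c(Y;\mathbb Z) \neq 0,$ and $\beta_2(Y) > 0$ by Theorem 3.1.

For the last statement it remains to treat aspherical $M.$ This is a theorem
of Yu [14]: zero is in the spectrum of any uniformly contractible complete
Riemannian manifold of bounded geometry which embeds coarsely in Hilbert
space.
\end{proof}

\begin{remark} The group $\mathbb F_2 \times \mathbb F_2 \times \mathbb F_2$
embeds coarsely in Hilbert space, so by [5] the last statement fails in
dimensions $n \geq 6.$ It also fails in dimension $5,$ by the following
routine variant of the construction in [5].

Let $K$ be the $3$-complex of [5], and let $W_2$ be a smooth regular
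neighborhood of its $2$-skeleton in $\mathbb R^6.$ The pair
$(W_2, \partial W_2)$ is $3$-connected. By general position the attaching
maps of the $3$-cells are therefore homotopic to disjoint embedded
$2$-spheres in the $5$-manifold $\partial W_2.$ Their normal bundles are
stably trivial of rank $3,$ hence trivial. Attaching $3$-handles along them
gives a $6$-manifold $W \simeq K$ with $\pi_1(\partial W) = \pi_1(W).$ The
$\ell^2$-cochain complex of the universal cover of $W$ is exact. By Lefschetz
duality so is the relative one, and hence so is that of the closed
$5$-manifold $\partial W.$ All its Laplacians are then invertible.

So among closed manifolds of dimension at most $4$ only aspherical
$4$-manifolds remain undecided by these results, while every higher dimension
has a counterexample.
\end{remark}

\begin{corollary} Suppose $\Gamma$ has property (T) and has a classifying
space with finite $3$-skeleton. If $H^2(\Gamma;\mathbb Z\Gamma) \neq 0,$ then
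the second $\ell^2$-Betti number of $\Gamma$ is positive. This applies to
every hyperbolic group with property (T) whose boundary satisfies
$\check H^1(\partial\Gamma;\mathbb Z) \neq 0.$
\end{corollary}

\begin{proof} Let $X$ be the finite $3$-skeleton. Then
$H^2_c(Y;\mathbb Z) = H^2(\Gamma;\mathbb Z\Gamma),$ and $\beta_2(Y)$ is the
second $\ell^2$-Betti number of $\Gamma.$ The group is infinite, since
$H^2(\Gamma;\mathbb Z\Gamma) = 0$ for finite groups. By Delorme's theorem
([1, Theorem 2.12.4]), $H^1(\Gamma;\mathcal H) = 0$ for every unitary
representation $\mathcal H.$ So $\Delta_1$ is invertible by Lemma 1.1, and
Theorem 3.1 applies. Hyperbolic groups have classifying spaces with finite
skeleta, and for them
$H^2(\Gamma;\mathbb Z\Gamma) \cong \check H^1(\partial\Gamma;\mathbb Z)$ by
[2].
\end{proof}

Lemma 2.2 also gives a lower bound on the amount of spectrum near zero.
Identify $\ell^2C^j(Y)$ with a finite direct sum of copies of
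$\ell^2(\Gamma)$ in such a way that $\delta_1$ is left multiplication by a
matrix $A$ over $\mathbb Z\Gamma.$ Let $F(\lambda)$ be the von Neumann trace
of the spectral projection of $|A|$ for the interval $(0,\lambda].$ The second
Novikov-Shubin invariant is
\[ \alpha_2(Y) = \liminf_{\lambda \rightarrow 0^+}
\frac{\log F(\lambda)}{\log \lambda}, \]
taken to be infinite if $F$ vanishes near $0.$

\begin{corollary} Suppose $\Gamma$ is infinite,
$H^2_c(Y;\mathbb Z) \neq 0,$ $\beta_2(Y) = 0,$ and $\ell^pH^1(Y) = 0$ for
some $2 \leq p < \infty.$ Then
\[ \alpha_2(Y) \leq \frac{p}{p-1}. \]
In particular $\alpha_2(Y) \leq 2$ for every finite $2$-complex with
nonamenable fundamental group all of whose $\ell^2$-Betti numbers vanish.
\end{corollary}

\begin{proof} Put $q = p/(p-1)$ and suppose that $\alpha_2(Y) > q.$ Then
$\int \lambda^{-q} \, dF(\lambda) < \infty.$ Let $A = V|A|$ be the polar
decomposition and put $T = |A|^{-1}V^*,$ the inverse being taken on the
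support of $|A|.$ The finiteness of the integral says that the entries of $T$
lie in the noncommutative $L^q$ space of the group von Neumann algebra
$L(\Gamma).$ Moreover $AT = VV^*$ is the projection onto the closure of the
range of $A.$

Choose a finitely supported integral $2$-cocycle $n$ whose class in
$H^2_c(Y;\mathbb Z)$ is nonzero, and view it as a column over
$\mathbb Z\Gamma.$ As $\beta_2(Y) = 0,$ it lies in the closure of the range
of $A.$ Hence $x = Tn$ is a column over $L^q(L(\Gamma))$ with $Ax = n.$ By
the Hausdorff-Young inequality [8], taking Fourier coefficients maps
$L^q(L(\Gamma))$ into $\ell^p(\Gamma),$ and it commutes with multiplication
by $\mathbb Z\Gamma.$ The Fourier coefficients of $x$ thus form a cochain
$h \in \ell^pC^1(Y)$ with $\delta h = n.$ This contradicts Lemma 2.2.

In the special case we have $\ell^2H^1(Y) = 0,$ and
$H^2_c(Y;\mathbb Z) \neq 0$ by Lemmas 2.2 and 2.3. Take $p = 2.$
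\end{proof}

\begin{remark} If $\ell^pH^1(Y) = 0$ for all finite $p \geq 2,$ the bound
becomes $\alpha_2(Y) \leq 1,$ and this is attained. Let $X$ be the product of
a figure eight and a circle. Its group is nonamenable with infinite center,
so these $\ell^p$-cohomology groups vanish (see [13]). The Laplacian on the
edges of the $4$-regular tree has a kernel of dimension $1$ followed by a
gap. For small $\lambda,$ $F(\lambda)$ is therefore the Haar measure of
$\{z \in \mathbb T : |1 - z| \leq \lambda\},$ and $\alpha_2(Y) = 1.$
\end{remark}

Birman [3] proved that an endomorphism of a finitely generated free group is
an automorphism if its Fox Jacobian is invertible over the integral group
ring. The last corollary, which comes from the proof of Lemma 2.1 rather than
from its statement, shows that a bounded inverse is enough.

\begin{corollary} Let $\theta$ be an endomorphism of the free group
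$\mathbb F_d$ on $x_1, \ldots, x_d,$ and let
$J = (\partial\theta(x_k)/\partial x_l)_{k,l}$ be its Fox Jacobian. If $J$ is
invertible in $M_d(C^*_r(\mathbb F_d)),$ then $\theta$ is an automorphism.
\end{corollary}

\begin{proof} Identify the $1$-cochains on the Cayley tree with the functions
on $\mathbb F_d \times \{1, \ldots, d\}.$ For such a cochain $h$ let
$Dh(g,k)$ be the sum of $h$ along the oriented path from $g$ to
$g\theta(x_k).$ As a $1$-chain this path is $g$ times the $k$th row of $J.$
So $D$ is the adjoint of right multiplication by $J,$ and it is invertible on
$\ell^2.$

Let $n$ be a finitely supported integer valued function on
$\mathbb F_d \times \{1, \ldots, d\},$ and let $h = D^{-1}n,$ a real $\ell^2$
cochain. On a tree there is a $\mathbb T$-valued function $u$ with
$u(e_+) = u(e_-)\exp(2\pi i h(e))$ for all edges $e,$ and as before
$\delta u \in \ell^2.$ Since $Dh$ is integral,
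\[ D(\delta u)(g,k) = u(g\theta(x_k)) - u(g)
= u(g)\big(\exp(2\pi i \, Dh(g,k)) - 1\big) = 0. \]
The injectivity of $D$ gives $\delta u = 0.$ Thus $h$ is integer valued, and
so finitely supported. We conclude that $D$ is a bijection of the finitely
supported integral cochains. On these it acts as right multiplication by
$J^*,$ so $J^*$ and $J$ are invertible over $\mathbb Z\mathbb F_d.$ Birman's
theorem completes the proof.
\end{proof}

\end{document}
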